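# Conformal blocks are integral and Hermitian over CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Godfard proved that the braid and mapping class group representations attached to braided, ribbon and modular fusion categories are semisimple. We prove that they are also integral: they preserve Hermitian lattices over the integers of one CM field, which depends only on the category. We prove Godfard's conjecture that every modular or ribbon fusion category is defined and Hermitian over a CM field. We deduce that a braided fusion category has property F if and only if all its Galois conjugates are unitary. In particular, property F implies weak integrality, with no further hypothesis.

## 1. Introduction

All fusion categories are over $\mathbb C$. Let $\mathcal C$ be a braided fusion category and $\Lambda$ a set of representatives of its simple objects. The pure braid group $PB_n$ acts on the spaces $\mathrm{Hom}(\nu,\lambda_1\otimes\dots\otimes\lambda_n)$. If $\mathcal C$ is ribbon, one gets representations of genus $0$ mapping class groups. If $\mathcal C$ is modular, one gets representations of central extensions of all mapping class groups, in which the central generator acts by a root of unity, the central charge. We call all of these the *quantum representations* of $\mathcal C$.

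In bases of the spaces $\mathrm{Hom}(\nu,\lambda\otimes\mu)$, the associator and the braiding are given by matrices $F$ and $R$. We say that $\mathcal C$ is *defined over* $K\subset\mathbb C$ if, in some bases, these matrices have entries in $K$. It is *Hermitian over* $K$ if moreover the spaces carry nondegenerate Hermitian forms, with matrices over $K$, for which $F$ and $R$ are isometries. It is *unitary* if this holds over $\mathbb C$ with positive definite forms.

### 1.1. Previous results

**Semisimplicity.** Godfard [G1] proved that all quantum representations are semisimple. Using Hodge structures [G2], he also showed that each one preserves a nondegenerate Hermitian form and is defined over some CM field, which may depend on the representation. He conjectured [G1, §1.3] that every modular, ribbon or braided fusion category is itself defined and Hermitian over a CM field.

Two recent counterexamples limit what can hold. Gannon, Schopieray and Yadav [GSY] found a modular category that is not defined over a cyclotomic field. Yang [Ya] found fusion categories, without braiding, that have no Hermitian structure.

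**Integrality.** To my knowledge, invariant lattices were known only for particular families of categories. These include quantum groups at roots of unity of prime order [MR, Gi, CL], and genus $0$ blocks of Lie type, which have geometric origin (see [BFM]).

**Property F.** The category $\mathcal C$ has *property F* if all its braid group representations have finite image. Naidu and Rowell [NR] conjectured that this is equivalent to *weak integrality*, meaning $\mathrm{FPdim}\,\mathcal C\in\mathbb Z$.

Li and Ruan [LR1], and independently Asher et al. [A+], proved that property F implies weak integrality when $\mathcal C$ is pivotal and satisfies a positivity condition on its Müger centre. This covers modular categories. Weakly group-theoretical categories have property F [GN], and in the modular case their mapping class group representations have finite image [LR2].

### 1.2. New results

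**Theorem A.** *Let $\mathcal C$ be a braided, ribbon or modular fusion category. There is a CM number field $K$, depending only on $\mathcal C$, such that every quantum representation of $\mathcal C$ has a model over $K$ which preserves an $\mathcal O_K$-lattice and a nondegenerate Hermitian form.*

Thus the image lies in an arithmetic subgroup of a unitary group, and all eigenvalues are algebraic units. The invariant of a coloured braid closure is a sum of traces multiplied by dimensions of simple objects. So all coloured link invariants of all ribbon fusion categories are algebraic integers.

**Theorem B.** *Every braided fusion category is defined over a CM number field. If it admits a pivotal structure, it is Hermitian over a CM number field. In particular, Godfard's conjecture holds for all modular and all ribbon fusion categories.*

**Theorem C.** *Let $\mathcal C$ be any braided fusion category.*

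1. *$\mathcal C$ is unitary if and only if all its braid group representations are unitarizable.*
2. *$\mathcal C$ has property F if and only if all its Galois conjugates are unitary. In that case $\mathcal C$ is weakly integral.*
3. *If $\mathcal C$ is modular and has property F, then all its mapping class group representations have finite image.*

Two cases remain open. We do not construct a Hermitian structure on a braided fusion category with no pivotal structure; conjecturally no such category exists [ENO, Conjecture 2.8]. We also do not prove that weak integrality implies property F. By Theorem C, that implication is equivalent to the unitarity of all weakly integral braided fusion categories.

### 1.3. Methods

Integrality (§2) is deduced from the vanishing of symmetric differentials, a strategy based on Gromov–Schoen [GS]; see [BKT]. We obtain the vanishing by averaging over colours with Frobenius–Perron weights. This produces holomorphic functions on the Ran space, and such functions are constant, a principle I recall from Beilinson–Drinfeld [BD]. Higher genus is treated with branched covers, as in the theory of permutation orbifolds.

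For Theorem B, the difficulty is that Hodge theory polarizes each conformal block separately. In §3 we make the polarizations compatible with gluing, using a dimension count and the Doplicher–Roberts theorem. In §4 we show that the resulting forms can be made Hermitian, and we descend to a CM field.

We write $\mathrm{FP}$ for the Frobenius–Perron dimension and put $\Delta=\mathrm{FP}(\mathcal C)$. We often omit the sign $\otimes$ between objects.

## 2. Integrality

Suppose that $\mathcal C$ is defined over a number field $K$. In the ribbon case assume that $K$ contains the twists. In the modular case assume that it also contains $\sqrt{\dim\mathcal C}$ and the central charge. The quantum representations are then defined over $K$.

**Theorem 2.1.** *Every quantum representation preserves an $\mathcal O_K$-lattice.*

A finitely generated subgroup $\Gamma\subset GL_d(K)$ is integral at almost all finite places. If it is bounded at the remaining ones, the $\mathcal O_K$-span of $\Gamma\,\mathcal O_K^d$ is an invariant lattice. We therefore fix a non-archimedean completion $E$ of $K$ and prove boundedness over $E$. Boundedness can be tested on a subgroup of finite index. For finitely generated groups it can also be tested on the semisimplification.

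### 2.1. Symmetric differentials

We use the following known results. Let $L$ be a semisimple $E$-local system on a smooth connected projective variety $X$.

- $L$ carries a pluriharmonic norm ([GS]; [DeM, Theorem A]). Off a closed set of measure zero, this norm is locally diagonal in a flat basis $(e_i)$, and the forms $\omega_i=\partial\log\|e_i\|$ are holomorphic.
- The coefficients of $\prod_i(T-\omega_i)$ extend to holomorphic symmetric differentials on $X$ [BBT, §10].
- This polynomial does not depend on the norm [DeM, Theorem B], and it commutes with pullback [BBT, Proposition 10.37].
- Pullbacks of $L$ to smooth projective varieties are semisimple ([Si], after embedding $E$ in $\mathbb C$).

For $k\ge1$ put
$$s_k(L)=\sum_i\omega_i^k\in H^0(X,\mathrm{Sym}^k\Omega^1_X).$$
For a general $L$, define $s_k(L)$ using its semisimplification. Then $s_k$ is additive in exact sequences and commutes with pullback. If all $s_k(L)$ vanish, the pluriharmonic norm is flat, so the monodromy is bounded.

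Call a local system on a smooth quasi-projective variety $U$ *admissible* if its monodromy has finite order around each puncture of each algebraic curve mapping to $U$. It suffices to check this around the boundary components of one normal crossing compactification.

By Selberg's lemma, an admissible $L$ has torsion-free monodromy on some finite étale Galois cover $U'\to U$. It therefore extends to every smooth projective compactification of $U'$. By functoriality and resolution of indeterminacies, the resulting differentials on $U'$ do not depend on the compactification. Hence they are Galois invariant and descend to $U$. This defines $s_k(L)$ for admissible $L$, with the same properties.

Extend $s_k$ linearly to *positive combinations* $\rho=\sum_j a_j[L_j]$, where the sum is finite and the $a_j$ are positive real numbers. Then:

$$s_k(\rho)=0\text{ for all }k\ge1\quad\Longrightarrow\quad\text{every }L_j\text{ is bounded.}\tag{2.1}$$

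Indeed, at any tangent vector the roots $\omega_{j,i}$ of the polynomials satisfy $\sum_j a_j\sum_i\omega_{j,i}^k=0$ for all $k\geq 1$. By the Vandermonde determinant and the positivity of the $a_j$, all these roots are zero.

### 2.2. A cabling criterion

Let $U_n\subset\mathbb C^n$ be the space of $n$ distinct ordered points, so that $\pi_1(U_n)=PB_n$. The local monodromies at the boundary of its Fulton–MacPherson compactification are products of powers of commuting Dehn twists. So a representation in which all Dehn twists have finite order is admissible.

Let $c:PB_n\to PB_{n+1}$ double the first strand. It is induced by $(z_1,z_2,\dots)\mapsto(z_1,z_1+\varepsilon,z_2,\dots)$.

**Proposition 2.2.** *For each $n\geq1$, let $\rho_n$ be a positive combination of admissible local systems on $U_n$. Suppose that, in the real Grothendieck groups,*

1. *$\rho_n$ is invariant under $S_n$;*
2. *$c^*\rho_{n+1}$ and $\rho_n$ agree on a subgroup of finite index in $PB_n$.*

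*Then every local system occurring in any $\rho_n$ has bounded monodromy.*

*Proof.* Fix $k\ge1$ and a polynomial $f$. Evaluate $s_k(\rho_n)$ on the vector field $\xi=\sum_j f(z_j)\partial_{z_j}$. This gives a holomorphic function $\Phi_n$ on $U_n$, which is symmetric by (1).

Choose $r$ such that the $r$-th power of the loop around $\{z_1=z_2\}$ acts trivially in every term of $\rho_{n+1}$. Substitute $z_2=z_1+t^r$. Let $W$ be the variety with coordinates $(t,z_1,z_3,\dots,z_{n+1})$ on which all the $z_j$ are distinct, except that $t=0$ is allowed. The terms of $\rho_{n+1}$ pull back and extend to admissible local systems on $W$. Their restrictions to $\{t=0\}=U_n$ give $c^*\rho_{n+1}$.

The field $\xi$ lifts to $W$. Its $\partial_t$-component is
$$\frac{f(z_1+t^r)-f(z_1)}{r\,t^{r-1}},$$
a polynomial divisible by $t$. So the lift is tangent to $\{t=0\}$, where it equals the field $\xi$ of $U_n$. By functoriality and (2), $\Phi_{n+1}$ extends continuously across the generic part of $\{z_1=z_2\}$, with value $\Phi_n$.

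By symmetry and the extension theorems of Riemann and Hartogs, each $\Phi_n$ is entire on $\mathbb C^n$. For $z\in\mathbb C^{n-1}$ we have $\Phi_{n+1}(x,x,z)=\Phi_n(x,z)$, and therefore
$$\Phi_{n+2}(x,x,y,z)=\Phi_{n+1}(x,y,z)=\Phi_{n+2}(x,y,y,z).$$
Differentiate in $x$ and set $y=x$. This gives $\partial_2\Phi_{n+2}(x,x,x,z)=0$. By symmetry $\partial_1\Phi_{n+2}$ and $\partial_3\Phi_{n+2}$ vanish there too. Hence $\Phi_n(x,z)=\Phi_{n+2}(x,x,x,z)$ does not depend on $x$.

Being symmetric, $\Phi_n$ is constant. Its value is $\Phi_n(x,\dots,x)=\Phi_1(x)$, which is $0$ because $U_1$ is simply connected. By interpolation, every tangent vector of $U_n$ is a value of some $\xi$. So $s_k(\rho_n)=0$ for all $k$, and (2.1) applies. ∎

### 2.3. Braid groups

Put $m_\lambda=\mathrm{FP}(\lambda)/\Delta$, and let $\Omega=\sum_\lambda m_\lambda\lambda$ in the real fusion ring. Then $\Omega X=\mathrm{FP}(X)\,\Omega$ for all $X$, and $\Omega^2=\Omega$. Set
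$$\rho_n=\sum_{\nu,\lambda_1,\dots,\lambda_n}m_{\lambda_1}\cdots m_{\lambda_n}\,[\mathrm{Hom}(\nu,\lambda_1\cdots\lambda_n)].$$
Dehn twists act with finite order by Vafa's theorem (see [G2, 2.17, 2.18]), and $\rho_n$ is $S_n$-invariant. By naturality of the braiding,
$$c^*\mathrm{Hom}(\nu,\lambda\mu\lambda_2\cdots\lambda_n)\cong\bigoplus_\kappa\mathrm{Hom}(\nu,\kappa\lambda_2\cdots\lambda_n)^{\oplus N_{\lambda\mu}^\kappa},$$
where $N_{\lambda\mu}^\kappa$ are the fusion coefficients. Since $\Omega^2=\Omega$, we get $c^*\rho_{n+1}=\rho_n$.

Proposition 2.2 now proves Theorem 2.1 for braided categories. The ribbon case follows, because boundary twists act by roots of unity.

### 2.4. All genera

Let $\mathcal C$ be modular, and let $\mu_K$ be the finite group of roots of unity in $K$. We use the standard properties of the modular functor [BK, Tu]. To a compact oriented surface $\Sigma$ with a colouring $\ell$ of its boundary circles, it assigns a space $\mathcal V(\Sigma,\ell)$. The mapping class group acts on this space up to scalars in $\mu_K$, and Dehn twists have finite order. Disjoint unions give tensor products, the gluing formula holds, and circles coloured by $\mathbf 1$ can be capped off.

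A *germ* is a representation of a finite-index subgroup of $PB_n$, up to restriction to smaller such subgroups. By Selberg's lemma, a homomorphism from such a subgroup to $GL_N(K)/\mu_K$ lifts to $GL_N(K)$ on a smaller one. Two lifts differ by a character of finite order, so they define the same germ.

**Construction.** Fix $d\ge1$. Let $D_n$ be a disc with $n$ holes. The braid group $B_n$ acts on $D_n$ by mapping classes, moving the holes by translations. Each tuple $\mathbf g=(g_1,\dots,g_n)\in S_d^n$ defines a $d$-sheeted cover $\Sigma_{\mathbf g}\to D_n$, possibly disconnected. Call the boundary circles over the holes *inner*.

A finite-index subgroup of $PB_n$ lifts to mapping classes of $\Sigma_{\mathbf g}$ that fix its boundary pointwise. So $\mathcal V(\Sigma_{\mathbf g},\ell)$ defines a germ. For $g\in S_d$, let $|g|$ be $d$ minus the number of cycles of $g$. Put
$$\rho'_n=\sum_{\mathbf g,\ell}\ \prod_{i=1}^n\frac{\Delta^{-|g_i|/2}}{d!}\prod_{C\text{ inner}}m_{\ell(C)}\cdot[\mathcal V(\Sigma_{\mathbf g},\ell)].$$
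Conjugation by $B_n$ permutes the terms and preserves their weights.

**Claim.** $c^*\rho'_{n+1}=\rho'_n$.

The surface $D_{n+1}$ is obtained by gluing a pair of pants into the first hole of $D_n$. Let $\Pi$ be the cover of this pair of pants with monodromies $g',g''$ around the two new holes and $g=g'g''$ around the old one. Fix colours $\mu_j^*$ on the circles over the old hole. Summing over the colours $\lambda_i$ of the other circles gives
$$\sum_{(\lambda_i)}\Big(\prod_i m_{\lambda_i}\Big)\dim\mathcal V(\Pi;(\lambda_i),(\mu_j^*))=\Delta^{(|g'|+|g''|-|g|)/2}\prod_j m_{\mu_j}.\tag{2.2}$$

To prove (2.2), note that both sides are multiplicative over components. So assume $\Pi$ is connected, of genus $\gamma$, with $b$ circles over the old hole. There is at least one $\lambda_i$. By the gluing formula, the left side is the coefficient of $\mathbf 1$ in
$$\Omega\cdot\prod_j\mu_j^*\cdot\Big(\sum_\lambda\lambda\lambda^*\Big)^{\gamma}.$$
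This coefficient is $\Delta^{\gamma-1}\prod_j\mathrm{FP}(\mu_j)=\Delta^{\gamma-1+b}\prod_j m_{\mu_j}$. The Riemann–Hurwitz formula gives $2(\gamma-1+b)=|g'|+|g''|-|g|$, which proves (2.2).

On a subgroup of finite index, cabled braids lift to mapping classes that are the identity on $\Pi$. Apply the gluing formula and (2.2). Each of the $d!$ factorizations $g=g'g''$ then gives the first hole the weight $(d!)^{-2}\Delta^{-|g|/2}\prod_j m_{\mu_j}$. Summing over the factorizations proves the claim.

**Boundedness of the germs.** Choose a finite-index normal subgroup $H$ of $B_n$, contained in $PB_n$, on which all terms of $\rho'_n$ are defined. Put
$$\rho_n=[B_n:H]^{-1}\,\mathrm{Res}_{PB_n}\mathrm{Ind}_H^{B_n}\rho'_n.$$
This combination is $S_n$-invariant. Its germ is the average of the $B_n$-conjugates of $\rho'_n$, which is $\rho'_n$. Its terms are admissible, because a power of each Dehn twist lifts to a product of powers of commuting Dehn twists. By Proposition 2.2, every germ $\mathcal V(\Sigma_{\mathbf g},\ell)$ is bounded.

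**Conclusion.** Fix a genus $\gamma$ and colours $\lambda_1,\dots,\lambda_k$. Adding trivial colours if necessary, assume $2\gamma-2+k>0$. Consider all choices of the following data:

- integers $d,n$ and a transitive tuple $\mathbf g\in S_d^n$ with product $1$, such that $\Sigma_{\mathbf g}$ has genus $\gamma$;
- an ordered set of $k$ inner circles.

By the Riemann existence theorem, each choice gives an algebraic family of branched covers of $\mathbb P^1$, with $k$ marked points, over a connected finite étale cover $U'$ of $U_n$.

Every $k$-pointed curve of genus $\gamma$ occurs in one of these families. Indeed, take a nonconstant map to $\mathbb P^1$ such that $\infty$ is neither a branch value nor the image of a marked point. Let the $z_i$ be the branch values and the images of the marked points.

There are only countably many families, so one of the maps $U'\to\mathcal M_{\gamma,k}$ is dominant. The image of $\pi_1(U')$ then has finite index in the pure mapping class group. For this family, colour the chosen circles by $\lambda_1,\dots,\lambda_k$ and all other circles by $\mathbf 1$. Up to $\mu_K$, the germ $\mathcal V(\Sigma_{\mathbf g},\ell)$ is the pullback of the given quantum representation. That representation is therefore bounded. This proves Theorem 2.1. ∎

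## 3. From forms on conformal blocks to forms on the category

Take $\mathcal C$ strict. A *word* is a finite sequence in $\Lambda\setminus\{\mathbf 1\}$, identified with its tensor product. The unit object is the empty word. For $\lambda\in\Lambda$, fix a dual $\lambda^*\in\Lambda$ with maps $\mathrm{coev}_\lambda:\mathbf 1\to\lambda\lambda^*$ and $\mathrm{ev}_\lambda:\lambda^*\lambda\to\mathbf 1$. Let $w^*$ be the reversed word of duals of $w$. Sesquilinear forms are antilinear in the first variable.

A *compatible system* is a family of nondegenerate sesquilinear forms $B$ on the spaces $\mathrm{Hom}(\nu,w)$, for $\nu\in\Lambda$ and $w$ a word, with the following properties. We have $B(\mathrm{id},\mathrm{id})=1$, braids are isometries, and for all words $a,w,b$ the decomposition
$$\mathrm{Hom}(\nu,awb)=\bigoplus_{\mu\in\Lambda}\mathrm{Hom}(\mu,w)\otimes\mathrm{Hom}(\nu,a\mu b)\tag{3.1}$$
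is orthogonal, with the product form on each summand. The matrices $F$ and $R$ are then isometries.

A *grading* is a natural endomorphism $P_{X,Y}$ of $X\otimes Y$ that is diagonalizable with real eigenvalues and vanishes when $X$ or $Y$ is $\mathbf 1$. For a full bracketing $t$ of a word $w$, define $P_t\in\mathrm{End}(w)$ recursively. It is $0$ on single letters, and
$$P_{(t,t')}=P_t\otimes1+1\otimes P_{t'}+P_{w,w'}.$$
Put $J_t=e^{i\pi P_t}$.

An object is *transparent* if its double braiding with every object is the identity. These objects form the Müger centre. In this section we assume one of the following:

- **(a)** $\mathcal C$ is nondegenerate and $P$ is any grading;
- **(b)** the Müger centre of $\mathcal C$ is $\mathrm{sVec}$ and $P=0$.

Case (b) is needed only for Theorem C.

Let $V(w)$ be the largest transparent subobject of $w$. We also write $V(t)$ when $t$ is a bracketing of $w$. In case (a), $V(w)$ is the vector space $\mathrm{Hom}(\mathbf 1,w)$. In case (b) it is a super vector space with even part $\mathrm{Hom}(\mathbf 1,w)$. Permutations then carry the usual signs, and all forms are required to make the even and odd parts orthogonal.

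In both cases $V(\lambda\lambda^*)=\mathbb C\,\mathrm{coev}_\lambda$. In case (b) this holds because the transparent fermion fixes no simple object [ENO2, Proposition 2.6]. For $x\in V(t)$ and $y\in V(t')$ we have
$$P_{(t,t')}(x\otimes y)=P_tx\otimes y+x\otimes P_{t'}y.\tag{3.2}$$

A *twisted braid* $V(t)\to V(t')$ is a map $e^{isP_{t'}}\beta\,e^{-isP_t}$, where $\beta$ is a braid and $s\in\mathbb R$.

**Definition 3.1.** A *weak polarization* is a family of sesquilinear forms $Q$ on the spaces $V(w)$ such that all twisted braids are isometries, and $h_t(x,y)=Q(x,J_ty)$ is positive definite Hermitian for every bracketing $t$.

No relation between words of different lengths is assumed.

**Proposition 3.2.** *If a weak polarization exists, then there is a compatible system $B$ such that, on each $\mathrm{Hom}(\nu,\lambda\mu)$, the operator $P$ is $B$-self-adjoint and $B(\cdot,e^{i\pi P}\cdot)$ is positive definite Hermitian.*

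We first record two consequences of Definition 3.1. The $h$-adjoint of a twisted braid $\gamma:V(t)\to V(t')$ is the twisted braid
$$\gamma^\star=J_t^{-1}\gamma^{-1}J_{t'}.\tag{3.3}$$
Also, on tensors $x_1\otimes\dots\otimes x_k$ with $x_i\in V(t_i)$, permuting or rebracketing the blocks $t_i$ commutes with the operators $J$, by (3.2). These *block moves* therefore preserve $h$ on such tensors.

### Step 1. A dimension count

Let $X$ be an object and $v$ a word. Consider pure braids whose first strand is $X$ and whose other strands are the letters of $v$. Let $\Gamma_v$ be the group of those that become trivial when the first strand is erased. It acts on $X\otimes v$ naturally in $X$, and it acts trivially if $X$ is transparent. Put
$$X[v]=(X\otimes v)\Big/\sum_{b\in\Gamma_v}\mathrm{im}(b-1).$$

**Lemma 3.3.** *There are a word $v$ and a nonzero map $u:\mathbf 1\to v$ such that the composite $X\xrightarrow{1\otimes u}X\otimes v\to X[v]$ vanishes for every non-transparent simple $X$.*

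*Proof.* The object $X[vv']$ is a quotient of $X[v]\otimes v'$, and braiding the letters of $v$ induces isomorphisms of the quotients. So it suffices to find one $u$ for each $X$ and take their tensor product.

Fix $X$. Choose a simple $\lambda$ whose double braiding $b$ with $X$ is not the identity. Put $Z=\mathrm{im}(b-1)\subset\lambda X$, $f=\mathrm{FP}(\lambda)$ and $R_N=X[\lambda^N]$.

Identify $X\lambda^{N+1}$ with $\lambda X\lambda^N$ by a braiding. Then $R_{N+1}$ is a quotient of $(\lambda\otimes R_N)/Y$, where $Y$ is the image of $Z\lambda^N$. The map $\lambda^*Z\to X$ adjoint to the inclusion of $Z$ is nonzero, hence surjective. So $\lambda^*Z\lambda^N\to R_N$ is surjective, and it factors through $\lambda^*Y$. This gives $\mathrm{FP}(Y)\ge\mathrm{FP}(R_N)/f$, and hence
$$\mathrm{FP}(R_N)\le(f-f^{-1})^N\,\mathrm{FP}(X).$$

Some simple $\mu$ occurs in $\lambda^N$ with multiplicity at least $f^N/\sum_\nu\mathrm{FP}(\nu)$. For $v=\lambda^N\mu^*$ we get
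$$\dim\mathrm{Hom}(\mathbf 1,v)\ge\frac{f^N}{\sum_\nu\mathrm{FP}(\nu)},\qquad\dim\mathrm{Hom}(X,X[v])\le(f-f^{-1})^N\,\mathrm{FP}(\mu).$$
For large $N$, the linear map from the first space to the second has nonzero kernel. ∎

### Step 2. Orthogonality of the transparent channel

For a consecutive subword $S$ of $w$, let $p_S$ be the idempotent of $V(w)$ that projects $S$ onto its transparent part. If $S$ is a bracket of $t$, then $p_S$ commutes with $P_t$ by naturality.

Let $\Lambda_0$ contain one element of each pair $\{\lambda,\lambda^*\}$ with $\lambda\neq\mathbf 1$. For $\lambda\in\Lambda_0$ define
$$\iota_\lambda:V(t)\to V\big((t,(\lambda,\lambda^*))\big),\qquad x\mapsto x\otimes\mathrm{coev}_\lambda.$$
Let $\pi_\lambda$ be its left inverse satisfying $\iota_\lambda\pi_\lambda=p_{\lambda\lambda^*}$.

**Lemma 3.4.** *For each $N$ there is a weak polarization on the words of length at most $N$ such that:*

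1. *$p_S$ is $h_t$-self-adjoint whenever $S$ is a bracket of $t$;*
2. *each $\iota_\lambda$ is $h$-isometric, so that $\iota_\lambda^\star=\pi_\lambda$.*

*Proof.* Let $Q$ be a weak polarization. Given a nonzero $u:\mathbf 1\to v$ and a bracketing $\tau$ of $v$, put
$$Q^u(x,y)=Q(x\otimes u,\,y\otimes J_\tau u).$$
By (3.2), this is a weak polarization, with $h^u_t(x,y)=h_{(t,\tau)}(x\otimes u,y\otimes u)$.

Take $u$ as in Lemma 3.3, and suppose that $p_Sx=0$ and $p_Sy=y$. We show that $Q^u(x,y)=0$. After a braid we may assume that $S$ ends the word $w$. Let $\Gamma_v$ act on $V(wv)$, treating $S$ as one cabled strand. By Lemma 3.3 and semisimplicity,
$$x\otimes u\in\sum_{b\in\Gamma_v}(b-1)V(wv).$$
Each $b$ is a $Q$-isometry and fixes $y\otimes J_\tau u$. Hence $Q^u(x,y)=0$. If $S$ is a bracket of $t$, then $J_t$ commutes with $p_S$, so $h^u_t(x,y)=0$ as well. This proves (1).

Now replace $Q$ by $Q^u$. Let $n_\lambda(w)$ be the largest number of disjoint pairs $\{\lambda,\lambda^*\}$ among the letters of $w$. On $V(w)$ use the form $Q^{u_w}$, where
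$$u_w=\bigotimes_{\lambda\in\Lambda_0}\mathrm{coev}_\lambda^{\otimes(N-n_\lambda(w))}$$
and each pair $\lambda\lambda^*$ is a bracket. The vector $u_w$ depends only on the multiset of letters of $w$. So these forms are still a weak polarization satisfying (1). The vectors $\iota_\lambda x\otimes u_{w\lambda\lambda^*}$ and $x\otimes u_w$ differ by a block move, which proves (2). ∎

### Step 3. Multiplicativity

**Lemma 3.5.** *There is a weak polarization $Q$ with the following two properties.*

1. *$Q(x\otimes y,x'\otimes y')=Q(x,x')\,Q(y,y')$ for $x,x'\in V(w)$ and $y,y'\in V(w')$.*
2. *For every consecutive subword $S$, the idempotent $e_S$ projecting $S$ onto its $\mathbf 1$-isotypic part is $Q$-self-adjoint.*

*Proof.* Let $\mathcal A(t,t')$ be the linear span of all maps $V(t)\to V(t')$ that are composites of the following generators: twisted braids, the $p_S$ for brackets $S$, the $\iota_\lambda$ and the $\pi_\lambda$.

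For the metrics of Lemma 3.4, the adjoint of each generator is a generator and does not depend on $N$. Each $f\in\mathcal A(t,t')$ involves only finitely many words. So its adjoint $f^\star$ lies in $\mathcal A(t',t)$ and is the same for all large $N$. Thus $\mathcal A$ is a C\*-category with finite-dimensional morphism spaces.

Define a category $\mathcal T$ whose objects are finite lists $\mathbf t=(t_1,\dots,t_k)$ of bracketed words. Put $\omega(\mathbf t)=\bigotimes_iV(t_i)$. This is the image of the self-adjoint idempotent $\prod_ip_{t_i}$ on the space $V$ of the concatenated word, with the blocks bracketed from the left. The morphisms of $\mathcal T$ are the compressions of morphisms of $\mathcal A$ to these subspaces. Block moves are unitary morphisms, and the inclusion of a list into its concatenation is an isometric morphism.

*Tensor products.* We claim that for every morphism $f$, the map $f\otimes\mathrm{id}$ is a morphism with adjoint $f^\star\otimes\mathrm{id}$. It suffices to check this on generators. For twisted braids it follows from (3.2) and (3.3), and for $p_S$ it is clear. The map $\iota_\lambda\otimes\mathrm{id}$ is $\iota_\lambda$ followed by a block move. It is therefore an isometric morphism with range projection $p_{\lambda\lambda^*}\otimes\mathrm{id}$, and its adjoint is $\pi_\lambda\otimes\mathrm{id}$. This proves the claim. So $\mathcal T$ is a symmetric tensor C\*-category with $\mathrm{End}(\mathbf 1)=\mathbb C$, and $\omega$ is a faithful symmetric tensor functor to super vector spaces.

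*Duals.* The nested cups $\mathbf 1\to ww^*$ and the nested caps $w^*w\to\mathbf 1$ are scalar multiples of composites of generators. Their compressions give a nondegenerate copairing and a nondegenerate pairing between $V(w)$ and $V(w^*)$. The zigzag composite is an invertible operator in the finite-dimensional algebra $\mathrm{End}_{\mathcal T}(w)$, so its inverse lies in that algebra too. Correcting the pairing by this inverse gives a duality.

*Reconstruction.* Complete $\mathcal T$ under direct sums and subobjects. The Doplicher–Roberts theorem [DR, Mü] says that a symmetric tensor C\*-category with duals, sums, subobjects and simple unit is unitarily equivalent to the category of finite-dimensional unitary representations of a compact group $G$. Here a central element of order at most $2$ defines the parity.

The functor $\omega$ preserves parity, because even objects are killed by some exterior power and odd objects by some symmetric power. Forgetting parity, $\omega$ is thus an ordinary fibre functor on $\mathrm{Rep}(G)$. Its tensor isomorphisms with the forgetful functor form a nonempty affine scheme [DM, Theorem 3.2]. There are countably many simple objects, so the coordinate ring has countable dimension. By the Nullstellensatz, the scheme has a $\mathbb C$-point.

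Transport the Hilbert structures along this isomorphism. We get inner products $k_{\mathbf t}$ on the spaces $\omega(\mathbf t)$ that are multiplicative and for which $\star$ is the adjoint. Put $Q(x,y)=k_t(x,J_t^{-1}y)$.

By (3.3), all twisted braids are $Q$-isometries. Applied to the trivial braid, this shows that $Q$ does not depend on $t$. Multiplicativity follows from (3.2) and the fact that $V(t)\otimes V(t')\to V((t,t'))$ is an isometric morphism. Choosing $t$ with $S$ as a bracket shows that $p_S$ is $Q$-self-adjoint.

In case (a) we have $e_S=p_S$. In case (b), use a braid to write $w=aS$. The image of $p_S$ is $V(a)\otimes V(S)$ with the product form. On it, $e_S$ is the projection onto the even part of $V(S)$, which is orthogonal. ∎

### Step 4. Factorization in all channels

Let $Q$ be as in Lemma 3.5. For $x\in\mathrm{Hom}(\nu,w)$, put $\hat x=(x\otimes1)\,\mathrm{coev}_\nu\in\mathrm{Hom}(\mathbf 1,w\nu^*)$. Define
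$$B(x,y)=Q(\hat x,\hat y)/\kappa_\nu,\qquad\kappa_\nu=Q(\mathrm{coev}_\nu,\mathrm{coev}_\nu)\ne0.$$
Let $p_\nu$ be the eigenvalue of $P$ on $\mathrm{coev}_\nu$. Then $e^{i\pi p_\nu}\kappa_\nu>0$ and $P_{(t,\nu^*)}\hat x=\widehat{P_tx}+p_\nu\hat x$. It follows that twisted braids are $B$-isometries and that $B(\cdot,J_t\cdot)$ is positive definite Hermitian.

To prove (3.1), braid $w$ past $a$ and put $c=ab\nu^*$. It then suffices to prove
$$Q\big((x\otimes1)Y,(x'\otimes1)Y'\big)=\begin{cases}B(x,x')\,Q(Y,Y')&\text{if }\mu=\mu',\\0&\text{otherwise,}\end{cases}\tag{3.4}$$
for $x:\mu\to w$, $x':\mu'\to w$, $Y:\mathbf 1\to\mu c$ and $Y':\mathbf 1\to\mu'c$.

Choose $\eta:\mathbf 1\to\mu^*\mu$ with $\mathrm{ev}_\mu\,\eta=1$, so that $e_{\mu^*\mu}=\eta\,\mathrm{ev}_\mu$. By multiplicativity and braid invariance, inserting $\eta$ at any position multiplies $Q$ by $Q(\eta,\eta)\ne0$. Put
$$Z=\hat x\otimes Y,\qquad Z'=(x'\otimes\eta\otimes1_c)Y',$$
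both in $\mathrm{Hom}(\mathbf 1,w\mu^*\mu c)$. We compute $Q(Z,Z')$ in two ways.

First, $e_{\mu^*\mu}$ fixes $Z'$, and $(1\otimes\mathrm{ev}_\mu\otimes1)Z=(x\otimes1)Y$. Hence
$$Q(Z,Z')=Q(e_{\mu^*\mu}Z,Z')=Q(\eta,\eta)\,Q\big((x\otimes1)Y,(x'\otimes1)Y'\big).$$

Second, $e_{w\mu^*}$ fixes $Z$, so $Q(Z,Z')=Q(Z,e_{w\mu^*}Z')$. If $\mu'\ne\mu$, then $e_{\mu'\mu^*}=0$, and this vanishes by naturality. If $\mu'=\mu$, then
$$(e_{\mu\mu^*}\otimes1)(1_\mu\otimes\eta)=z_\mu\,\mathrm{coev}_\mu\otimes1_\mu$$
for some scalar $z_\mu$. So $e_{w\mu^*}Z'=z_\mu\,\hat x'\otimes Y'$, and $Q(Z,Z')=z_\mu\,Q(\hat x,\hat x')\,Q(Y,Y')$.

This proves (3.4) up to a factor that depends only on $\mu$. Taking $x=x'=\mathrm{id}_\mu$ shows that the factor is $1$. Thus $B$ is a compatible system.

### Step 5. The grading is self-adjoint

For a function $a$ on $\Lambda$, let $\partial a$ denote the scalar $a(\lambda)+a(\mu)-a(\nu)$ on $\mathrm{Hom}(\nu,\lambda\mu)$.

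Let $t,t'$ be the two bracketings of a three-letter word. The maps $e^{isP_{t'}}e^{-isP_t}$ are $B$-isometries, so $P_{t'}-P_t$ is $B$-self-adjoint. Let $P^\dagger$ be the $B$-adjoint of $P$, and put $A=P-P^\dagger$. By (3.1) we get $A_t=A_{t'}$, that is,
$$A_{X,Y}\otimes1+A_{XY,Z}=1\otimes A_{Y,Z}+A_{X,YZ}.$$
So $A$ is a Davydov–Yetter $2$-cocycle. By Ocneanu rigidity [ENO, Theorem 2.27], it is a coboundary $\partial a$. In particular $A$ is a scalar on each $\mathrm{Hom}(\nu,\lambda\mu)$. Its trace there is $\mathrm{tr}\,P-\overline{\mathrm{tr}\,P}=0$. Hence $A=0$, and Proposition 3.2 is proved. ∎

## 4. Proof of Theorem B

### 4.1. The input from Hodge theory

We use the main theorem of [G2], which builds on [G1]. For a braided fusion category, the spaces $\mathrm{Hom}(\nu,\lambda_1\cdots\lambda_n)$ form local systems on compact moduli stacks of twisted curves. The theorem says that these local systems carry polarizable complex variations of Hodge structure with rational Hodge degrees, compatible with the gluing, unit and permutation isomorphisms. Moreover, any two such structures differ by shifting degrees by $\sum_i\delta(\lambda_i)-\delta(\nu)$, for a function $\delta$ with $\delta(\mathbf 1)=0$.

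Write $f^*$ for the dual of a morphism $f$.

**Lemma 4.1.** *A nondegenerate braided fusion category has a grading $P$ that admits a weak polarization and satisfies*
$$(P_{\lambda,\mu})^*=P_{\mu^*,\lambda^*}+\delta(\lambda)+\delta(\mu)-\delta(\nu)\quad\text{on }\mathrm{Hom}(\nu^*,\mu^*\lambda^*)\tag{4.1}$$
*for some real function $\delta$ with $\delta(\mathbf 1)=0$.*

*Proof.* Let $P$ act by $p$ on the $(p,q)$-part of $\mathrm{Hom}(\nu,\lambda\mu)$. Each bracketing $t$ is a boundary point of the moduli stack. By compatibility with gluing, the Hodge grading at that point is $P_t$.

Choose polarizations of the local systems $\mathrm{Hom}(\mathbf 1,w)$, and sum over permutations to make them permutation invariant. Let $h$ be the resulting Hodge metric. Then $Q=h(\cdot,e^{-i\pi P}\cdot)$ is flat, hence braid invariant. The Hodge decomposition is $h$-orthogonal, so each $e^{isP_t}$ is a $Q$-isometry. Thus $Q$ is a weak polarization.

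Taking duals identifies
$$\mathrm{Hom}(\nu^*,\lambda_n^*\cdots\lambda_1^*)\cong\mathrm{Hom}(\lambda_1\cdots\lambda_n,\nu)\cong\mathrm{Hom}(\nu,\lambda_1\cdots\lambda_n)^\vee.$$
The dual of the braiding of $X$ with $Y$ is the braiding of $X^*$ with $Y^*$. So the braid generator $\sigma_{n-i}$ on the left corresponds to the contragredient action of $\sigma_i^{-1}$ on the right. The left local system is therefore the pullback of the right one along the antiholomorphic involution
$$(z_1,\dots,z_n)\mapsto(-\bar z_n,\dots,-\bar z_1).$$

Dualizing a variation of Hodge structure negates its degrees. An antiholomorphic pullback is a variation of Hodge structure after negating the degrees again. The identifications respect gluing, units and permutations, because $f\mapsto f^*$ respects composition, tensor products and braidings. So the operators $(P_{\lambda,\mu})^*$ come from a second Hodge structure on the same family of local systems. The uniqueness statement gives (4.1). ∎

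### 4.2. Hermitian forms over $\mathbb C$

**Proposition 4.2.** *Every braided fusion category has a compatible system. If the category is pivotal, the system can be chosen Hermitian.*

*Proof.* The Drinfeld centre of $\mathcal C$ is nondegenerate [DGNO, Corollary 3.9]. It contains $\mathcal C$ as a full braided subcategory, and it is pivotal if $\mathcal C$ is. So we may assume that $\mathcal C$ is nondegenerate. Lemma 4.1 and Proposition 3.2 then give a compatible system $B$.

On $\mathrm{Hom}(\nu,\lambda\mu)$ the eigenspaces of $P$ are $B$-orthogonal. On the $p$-eigenspace, $B$ is $e^{-i\pi p}$ times a positive definite Hermitian form. Assume now that $\mathcal C$ is pivotal. We show that the eigenvalues $p$ become integers after a shift.

For a morphism $f:w\to w'$, define $f^\dagger:w'\to w$ by $B(fx,y)=B(x,f^\dagger y)$. The operation $\dagger$ is antilinear and reverses composition. By (3.1) it preserves tensor products. For $x,y:\nu\to w$ we have $x^\dagger y=B(x,y)\,\mathrm{id}_\nu$. We do not assume that $\dagger$ is an involution.

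Let $\widetilde{\mathrm{ev}}_\lambda:\lambda\lambda^*\to\mathbf 1$ and $\widetilde{\mathrm{coev}}_\lambda:\mathbf 1\to\lambda^*\lambda$ be given by the pivotal structure. Since $\dagger$ preserves the zigzag identities, there are scalars $a_\lambda\ne0$ with
$$\mathrm{coev}_\lambda^\dagger=a_\lambda\,\widetilde{\mathrm{ev}}_\lambda,\qquad\mathrm{ev}_\lambda^\dagger=a_\lambda^{-1}\,\widetilde{\mathrm{coev}}_\lambda.$$
Extend $a$ multiplicatively to words. By pivotality, the two dualities define the same dual morphism $f^*$. Applying $\dagger$ to the formula for $f^*$ therefore gives
$$(f^*)^\dagger=\frac{a_w}{a_{w'}}\,(f^\dagger)^*\qquad\text{for }f:w\to w'.\tag{4.2}$$

Let $x:\nu\to\lambda\mu$ be nonzero with $Px=px$. Put $x'=(x^\dagger)^*:\nu^*\to\mu^*\lambda^*$. By (4.2) and the identity $x^\dagger x^{\dagger\dagger}=(x^\dagger x)^\dagger$,
$$B(x',x')=\frac{a_\lambda a_\mu}{a_\nu}\,\overline{B(x,x)}.\tag{4.3}$$
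Since $P^\dagger=P$, we have $(P_{\lambda,\mu})^*x'=(x^\dagger P)^*=px'$. By (4.1), $Px'=(p-\partial\delta)x'$.

Write $a_\lambda=|a_\lambda|e^{i\pi\varphi(\lambda)}$, with $\varphi(\mathbf 1)=0$. Comparing arguments in (4.3) gives
$$-(p-\partial\delta)\equiv\partial\varphi+p\pmod 2.$$
So $p\in\partial\gamma+\mathbb Z$, where $\gamma=(\delta-\varphi)/2$.

Now multiply $B$ on $\mathrm{Hom}(\nu,\lambda_1\cdots\lambda_n)$ by $\exp\big(i\pi(\sum_j\gamma(\lambda_j)-\gamma(\nu))\big)$. The result is again a compatible system. On each eigenspace of $P$ in $\mathrm{Hom}(\nu,\lambda\mu)$ it is a positive or negative definite Hermitian form. By (3.1), the whole system is Hermitian. ∎

### 4.3. Descent to a CM field

We use Moret-Bailly's theorem [MB, Théorème 1.3] in the following form. Let $k$ be a totally real number field and $Y$ a smooth geometrically irreducible $k$-variety with a real point at every real place. Then $Y$ has a point over a finite totally real extension of $k$.

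Let $\mathcal X$ be the $\mathbb Q$-variety of tuples $x=(F,R)$, normalized on the unit object, that define a braided fusion category with the fusion rules of $\mathcal C$. The connected group
$$\mathbb G=\prod_{\lambda,\mu\neq\mathbf 1}\ \prod_\nu GL(N_{\lambda\mu}^\nu)$$
acts on $\mathcal X$ by change of bases. By Ocneanu rigidity [ENO, Theorems 2.28 and 2.31, Remark 2.33], there are finitely many orbits. They are defined over $\overline{\mathbb Q}$ and are permuted by $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$.

Let $j$ replace $F$ and $R$ by their inverse transposes, which describe the opposite category. This is an involution of $\mathcal X$ defined over $\mathbb Q$, and $j(g\cdot x)=(g^{\mathsf T})^{-1}\cdot j(x)$. Forms with Gram matrices $B\in\mathbb G(\mathbb C)$ make $F$ and $R$ isometries exactly when
$$B\cdot x=j(\bar x).\tag{4.4}$$

By Proposition 4.2, every orbit $O$ satisfies $\overline O=j(O)$. So complex conjugation acts on the set of orbits as $j$ does, and hence commutes with the whole Galois action. The number field cut out by this action is therefore CM or totally real. In particular, the orbit $O$ of $\mathcal C$ is defined over $k(i)$ for some totally real number field $k$.

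The Weil restriction of $O$ from $k(i)$ to $k$ is smooth and geometrically irreducible, and it has real points at all real places. Moret-Bailly's theorem gives a point of $O$ over $k'(i)$, with $k'$ totally real. So $\mathcal C$ is defined over a CM field.

Now let $\mathcal C$ be pivotal. Let $Y$ be the $k$-variety of pairs $(x,B)$ satisfying (4.4), where $x$ lies in the Weil restriction of $O$ and $B$ is a tuple of invertible Hermitian matrices. Over $\overline{\mathbb Q}$ it becomes
$$\{(x,x',B)\in O\times\overline O\times\mathbb G:\ B\cdot x=j(x')\},$$
because the conjugate equation $B^{\mathsf T}\cdot x'=j(x)$ is equivalent to the displayed one. Since $j(\overline O)=O$, this variety is isomorphic to $O\times\mathbb G$. So $Y$ is smooth and geometrically irreducible.

All Galois conjugates of $\mathcal C$ are pivotal. By Proposition 4.2, $Y$ has a real point at every real place of $k$. Moret-Bailly's theorem shows that $\mathcal C$ is Hermitian over a CM field $K$.

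Finally, for ribbon $\mathcal C$ we compare with Turaev's definition [Tu, II.5], which is the one used in [G1]. Adjoin to $K$ the twists, which are roots of unity. Take as objects the $\Lambda$-graded $K$-vector spaces with nondegenerate Hermitian forms, and use $B$ to define the forms on tensor products. Adjunction is then an involution for which the associator, braiding and twist are unitary.

The remaining axiom is $\mathrm{coev}^\dagger=\widetilde{\mathrm{ev}}$; the axiom for $\mathrm{ev}$ follows from it by the zigzag identities. For simple $\lambda$ it holds up to the scalar $a_\lambda=\mathrm{coev}_\lambda^\dagger\mathrm{coev}_\lambda/\dim\lambda$. This scalar is real, since dimensions in a spherical fusion category are real [ENO]. Multiplying the form on the chosen dual object by $a_\lambda^{-1}$ removes it. For general objects, use in addition the dual forms on multiplicity spaces. This proves Theorem B. ∎

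## 5. Proofs of Theorems A and C

**Proof of Theorem A.** By Theorem B, $\mathcal C$ is defined over a CM field. Enlarge it to a field $K$ as in §2. This field is still CM, because the twists and the central charge are roots of unity and $\dim\mathcal C$ is totally positive [ENO, Theorem 2.3]. Theorem 2.1 gives the lattices.

The invariant Hermitian forms on a $K$-representation form a vector space over the maximal real subfield of $K$. Its extension to $\mathbb R$ is the space of invariant Hermitian forms on the complex representation. By [G1, §1.3] the latter contains a nondegenerate form. By density, so does the former. ∎

**Proof of Theorem C.** (1) The braid group representations of a unitary category are unitary. Conversely, suppose that they are all unitarizable.

Let $\mathrm{Rep}(G)$ be the maximal Tannakian subcategory of the Müger centre, and let $\mathcal D$ be the de-equivariantization of $\mathcal C$ by it. By [DGNO, §4], $\mathcal D$ is a braided fusion category with Müger centre $\mathrm{Vec}$ or $\mathrm{sVec}$, and $\mathcal C\simeq\mathcal D^G$.

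Every object of $\mathcal D$ is a summand of an object in the image of the braided functor $\mathcal C\to\mathcal D$. So the braid group images of $\mathcal D$ are also relatively compact. Averaging over their closures gives a weak polarization for $P=0$. By Proposition 3.2, $\mathcal D$ is unitary.

Reutter [Re] proved that forgetting the unitary structure is an equivalence from the $2$-groupoid of unitary fusion categories to that of unitarizable ones. So we may take the action of $G$ on $\mathcal D$ to be unitary. By averaging, every equivariant object is then isomorphic to a unitarily equivariant one. Hence $\mathcal C\simeq\mathcal D^G$ is unitary.

(2) Property F is preserved by Galois conjugation, and representations with finite image are unitarizable. By (1), property F implies that all Galois conjugates are unitary.

Conversely, suppose that they are all unitary. The image of a braid group in $GL_d(K\otimes_{\mathbb Q}\mathbb R)$ is then relatively compact. By Theorem A it is also discrete, so it is finite.

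A unitary fusion category satisfies $\dim=\mathrm{FPdim}$. So in this situation $\sigma(\dim\mathcal C)=\mathrm{FPdim}\,\mathcal C$ for every Galois automorphism $\sigma$. The algebraic integer $\mathrm{FPdim}\,\mathcal C$ is therefore rational.

(3) By (2), each Galois conjugate of $\mathcal C$ is unitary. Its braid group local systems therefore carry the Hodge structure concentrated in bidegree $(0,0)$. By the extension result of [G2] (stated in §1.3 there), any Hodge structure on the braid group local systems of a modular category extends to its whole modular functor.

By the gluing formula, this extension is concentrated in one bidegree on every conformal block. So all Galois conjugates of all mapping class group representations are unitarizable. As in (2), Theorem A shows that their images are finite. ∎
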